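# A zero-temperature Fermi liquid for generic Fermi curves in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feldman, Knörrer and Trubowitz proved that zero-temperature renormalized perturbation theory converges, and that the momentum distribution jumps, for fermions in the plane with a single strictly convex, strongly asymmetric Fermi curve. We remove convexity and connectedness, admit lattice models with umklapp scattering, and allow pair potentials decaying like $|\mathbf x|^{-\alpha}$ for any $\alpha>2$. Our hypotheses follow from theirs and hold for a generic smooth band function.

## 1. Results

### Previous work

To my knowledge, the strongest zero-temperature result for an extended Fermi surface is still that of Feldman, Knörrer and Trubowitz [1, Theorems I.4 and I.5]. They assume that:

- momentum space is $\mathbb R^2$ and the dispersion relation is at least $C^{12}$;
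- the Fermi curve is connected, strictly convex with nonvanishing curvature, and strongly asymmetric;
- the interaction has at least six moments.

At positive temperature, convergence is known for symmetric convex curves [5, 6], and partial convergence results exist for the square Fermi curve [7]. Sector counting for strictly convex $C^2$ curves is studied in [8]. General non-nested Fermi surfaces were treated in [4] order by order, without convergence.

### Setting

Position space $X$ is $\mathbb R\times\mathbb R^2$ or $\mathbb R\times\mathbb Z^2$. Momenta are $k=(k_0,\mathbf k)\in\mathbb R\times B$, with $B=\mathbb R^2$ or $\mathbb T^2$.

Let $r\ge3$ and let $e\in C^{r+1}(B)$ be real and bounded away from zero at infinity. Assume that $F=\{e=0\}$ is nonempty and that $\nabla e\ne0$ on $F$. Let $U\in C_c^\infty(B;[0,1])$ equal 1 near $F$. On the lattice, $U\equiv1$ is allowed.

Fix $\varphi\in C_c^\infty((-2,2);[0,1])$ equal to 1 on $[-1,1]$. As in [1], the covariance with infrared cutoff $\Lambda$ and counterterm $K(\mathbf k)$ is
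$$C^\Lambda=\frac{U-\nu_\Lambda}{E+(1-\nu_\Lambda)K},\qquad E=ik_0-e(\mathbf k),\qquad \nu_\Lambda=\varphi(|E|^2/\Lambda^2).$$
Equal-time values are limits from a fixed side.

Fix any $\delta\in(0,1/8]$. An interaction is $\int V\,\bar\psi\psi\bar\psi\psi$, where $V$ is a translation invariant, $SU(2)$ invariant complex measure with
$$\|V\|=\sum_{\rm spins}\int_{X^4/X}(1+\operatorname{diam}_0)^{1+\delta}(1+\operatorname{diam})^\delta\,d|V|<\infty .$$
Here $\operatorname{diam}_0$ and $\operatorname{diam}$ are the temporal and spatial diameters of the four points.

Given finitely many points $p\in F$, choose Cartesian coordinates in which none of their tangents is vertical. Near $p$, write $F$ as $p+(x,f_p(x))$.

A *collision* is a point of $F^4$ with $p_1+p_2=p_3+p_4$ in $B$. It is *trivial* if $p_1\in\{p_3,p_4\}$. A nontrivial collision is *caustic* if the tangents at $p_2,p_3,p_4$ are parallel. In that case we call $p_1$ *hot*.

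**(H1)** The curvature of $F$ has only simple zeros, and distinct inflection points have nonparallel tangents.

**(H2)** For all $p,q\in F$, the function $f_p(x)+f_q(-x)$ has a nonzero derivative of order at most $r$ at 0. So does $f_p(x)-f_q(x)$ if $p\ne q$.

**(H3)** At every caustic collision:

- the tangent at $p_1$ is not parallel to the other three;
- $\kappa_3\kappa_4\ne\kappa_2(\kappa_3+\kappa_4)$, where $\kappa_a=f''_{p_a}(0)$;
- none of $p_2,p_3,p_4$ is hot.

**Theorem 1.** Assume (H1)–(H3). There are a ball $\mathcal B$ about $V=0$ and an analytic map $V\mapsto K(V)$ on $\mathcal B$, with $K(0)=0$, such that the following hold.

1. $K(V)$ is supported in $\{U=1\}$ and has an integrable Fourier transform.
2. For all small $\Lambda>0$ and all $n$, the Taylor series in $V$ of the connected Green's function $G^\Lambda_{2n}$ with counterterm $K(V)$ converges on $\mathcal B$. As $\Lambda\to0$, $G_{2n}^\Lambda$ converges uniformly in the positions and in $V$ to an analytic function $G_{2n}$.
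3. $\hat G_2$ is continuous off $\{0\}\times F$. There is a continuous function $z(\mathbf k)=1+O(\|V\|)$ with
$$\hat G_2(k)=\frac{1+o(1)}{iz(\mathbf k)k_0-e(\mathbf k)}\qquad\text{as }E(k)\to0 .$$
4. The momentum distribution $n(\mathbf k)=\lim_{\tau\downarrow0}\int\frac{dk_0}{2\pi}e^{ik_0\tau}\hat G_2(k)$ is continuous off $F$. At $p\in F$, its limit from $\{e<0\}$ minus its limit from $\{e>0\}$ equals $1/z(p)$.

If reversing all frequencies conjugates $\hat V$, then $K$ and $z$ are real.

**Proposition 2.** (a) The hypotheses of [1] imply (H1)–(H3).

(b) For a residual set of $e\in C^\infty(\mathbb T^2)$, zero is a regular value and (H1)–(H3) hold with $r=4$.

Thus any smooth band function, whatever the shape of its Fermi curve, can be approximated by ones to which the theorem applies. Pair potentials with tail $|\mathbf x|^{-\alpha}$ are allowed for $\alpha>2$, whereas [1] needs $\alpha>8$.

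As in [1], the theorem uses a counterterm and excludes even dispersion relations. I do not extend the further regularity results of [1], such as its Theorem I.7.

### Method and credit

Sectors come from [3], and gains from overlapping loops from [4]. Wick ordering, norms with one, three and five fixed sectors, and the isolation of ladders follow [1, 2]. No estimate from these papers is assumed.

There are three further ingredients.

- Without convexity, the standard sector counts for both four and six legs can fail. We repair the first with slowly growing weights and the second with a non-concentration estimate.
- A Cauchy estimate turns gains for individual graphs into summable nonperturbative gains.
- A change of variables absorbs the particle–hole ladders. It rests on the familiar fact that a linearized bubble vanishes when its two frequencies have the same sign.

## 2. Geometry

Fix $\varepsilon_1$ so small that $\{|e|\le5\varepsilon_1\}$ is a tubular neighbourhood of $F$ on which $U=1$. Let $\pi$ be its normal projection onto $F$. For a large constant $M$ and $j\ge1$, put
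$$\varepsilon_j=\varepsilon_1M^{1-j},\qquad l_j=\varepsilon_j^{1/2},\qquad \nu_j=\nu_{\varepsilon_j},\qquad N_j=\{|E|\le3\varepsilon_j\}.$$
Set $\varepsilon_0=1$. We omit the index $j$ when it is clear.

Implicit constants may depend on $e,U,\varphi,\delta,M$, but not on the scale. The letter $c$ denotes a small positive constant. A sequence is *negligible* if it decays faster than every power of $j$.

On each component of $F$, choose equally spaced points with spacing between $l/2$ and $l$. Let $I_s$ be the arc of four spacings centred at one of them. The *sector* $s$ is $\{k\in N_j:\pi(\mathbf k)\in I_s\}$. For $M$ large, every subset of $N_j$ of diameter $O(l_j)$ used below lies in a sector of each scale $i<j$.

Let $H$ be the set of hot points. Define
$$\varpi(d)=\exp\big((\log_+ d^{-1})^{1/4}\big),\qquad \omega(s)=\varpi\big(\operatorname{dist}(I_s,H)+l\big),\qquad \Omega=\varpi(l),$$
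with $\omega=1$ if $H$ is empty. The function $\varpi$ is submultiplicative and grows more slowly than every power of $1/d$. Also $1\le\omega\le\Omega\le e^{Cj^{1/4}}$.

We use van der Corput's sublevel estimate: if $|f^{(n)}|\ge c$ on an interval, then $|\{|f|\le\rho\}|\lesssim\rho^{1/n}$. In particular, (H1) gives:

**(D)** The points of $F$ whose tangent is within angle $\beta$ of a given line are covered by $O(1)$ arcs of length $O(\beta^{1/2})$.

Call four sectors *compatible* if they contain momenta with $k_1+k_2=k_3+k_4$.

**Lemma 3.** The set $H$ is finite. Let $l\le b\le1$, and let $I_2,I_3,I_4$ be arcs of length at most $b$. For every $s_1$,
$$l\sum\omega(s_2)\omega(s_3)\omega(s_4)\lesssim\varpi(b)^{-1/2}\omega(s_1),\tag{1}$$
where the sum is over compatible sectors with $I_{s_a}\cap I_a\ne\emptyset$ for $a=2,3,4$.

*Proof.* By compactness, it suffices to work near one collision and to take $j$ large. Write $f_a=f_{p_a}$, $x_2=x_3+x_4-x_1$, and
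$$\Phi=f_1(x_1)+f_2(x_2)-f_3(x_3)-f_4(x_4).$$
Compatible sectors give a point with $|\Phi|\lesssim l^2$ and $x_1=x_1^0+O(l)$, where $x_1^0$ is fixed by $s_1$. Each square of side $l$ in the $(x_3,x_4)$-plane accounts for $O(1)$ triples. Gradients below are taken in that plane.

Two kinds of contribution are harmless.

*Trivial lines.* If $x_3=x_1+O(l)$, then $\omega(s_3)\lesssim\omega(s_1)$ and $\omega(s_4)\lesssim\omega(s_2)$. These triples contribute $O(b^{1/2})\omega(s_1)$. The same holds with 3 and 4 exchanged.

*Good curves.* Suppose that $\nabla\Psi\ne0$ and that, at $x_1=0$, the function $\Psi$ vanishes to finite order on each line $x_a=0$, $a=2,3,4$. Along the curve $\Psi(x_1^0,\cdot)=0$, each $x_a$ then has some derivative bounded away from zero, uniformly for small $x_1^0$. By the sublevel estimate, all powers of the three weights have bounded integrals along the curve. By Cauchy–Schwarz, points within $O(l)$ of it contribute $O(b^{1/2})$.

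There are four types of collision.

(i) *Nontrivial and not caustic.* Here $\nabla\Phi=(f_2'-f_3',f_2'-f_4')\ne0$. The function $\Psi=\Phi$ defines a good curve by (H2).

(ii) *$p_1=p_3\ne p_2=p_4$, or the same with 3 and 4 exchanged.* With $t=x_1-x_3$,
$$\Phi=t\Psi,\qquad \Psi=\int_0^1[f_1'(x_1-\sigma t)-f_2'(x_2+\sigma t)]\,d\sigma .$$
Thus $|t|\lesssim l$ or $|\Psi|\lesssim l$. The second alternative occurs only if the tangents at $p_1,p_2$ are parallel. By (H1), $\kappa_1$ and $\kappa_2$ are then not both zero, so
$$\nabla_{t,x_2}\Psi=-\big(\tfrac12(\kappa_1+\kappa_2),\kappa_2\big)\ne0 .$$
The curve is good, by (H1) on $x_3=0$ and by (H2) on the other two lines.

(iii) *All four points are equal.* With $u=x_3-x_1$ and $v=x_4-x_1$,
$$\Phi=uv\Psi,\qquad\Psi=\int_0^1\!\!\int_0^1 f_1''(x_1+\sigma u+\sigma'v)\,d\sigma\, d\sigma'.$$
If $\kappa_1\ne0$, only trivial lines occur. Otherwise $\nabla_{u,v}\Psi$ is a nonzero multiple of $(1,1)$ at the collision, and the curve is good by (H2).

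Consider the points farther than $Cl$ from this curve and the two trivial lines. Their $l$-neighbourhood lies in $\{|uv\Psi|\lesssim l^2\}$, where two of the three factors have product $O(l^{4/3})$. Any two factors are local coordinates, so this set has area $O(l^{4/3}|\log l|)$. It contributes $O(l^{1/3}|\log l|\Omega^3)$, which suffices.

(iv) *Caustic.* By (H3), the Hessian of $\Phi$ in $(x_3,x_4)$ is nondegenerate and $\partial_1\Phi\ne0$. The Morse lemma gives
$$\Phi=h(x_1)\pm y_1^2\pm y_2^2,\qquad h(0)=0,\quad h'(0)\ne0 .$$
The weights of $s_2,s_3,s_4$ are bounded by (H3). Moreover $\omega(s_1)\gtrsim\varpi(d)$, where $d=|x_1^0|+l$.

The relevant points lie in $\{|\Phi(x_1^0,\cdot)|\lesssim l\}$, which has area $O(l|\log d|)$. If $d\le Cb$, this proves (1), because $|\log d|\lesssim\varpi(d)^{1/2}$. If $d>Cb$, the gradient is at least $cd^{1/2}$ on this set. Its intersection with a square of side $O(b)$ then has area $O(lbd^{-1/2})=O(lb^{1/2})$.

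It remains to check that $H$ is finite. This uses only the local forms of $\Phi$. In (i)–(iii), nearby nontrivial collisions have $\nabla\Phi\ne0$, so they are not caustic. In (iv), the caustic collision is isolated. Compactness finishes the proof. ∎

For two sectors, put $T=s-s'$ and $T_A=\{t\in T:|\mathbf t|\ge A\varepsilon\}$. Fix a small $r_0>0$.

**Lemma 4.** Let $1\le A\le1/l$.

(a) At most $O(l^{c-1})$ sectors $\sigma$ satisfy $(s+s'-\sigma)\cap N_j\ne\emptyset$.

(b) At most $O(A^{-c}/l)$ sectors $\sigma$ satisfy $(\sigma\pm T_A)\cap N_j\ne\emptyset$.

(c) For $p$ outside a subset of $F$ of length $O(A^{-c})$, we have $|\nabla e(p)\cdot\mathbf t|\gtrsim A^{1/2}\varepsilon$ for all $t\in T_A$ with $|\mathbf t|\le r_0$.

*Proof.* Part (a) follows from (H2), compactness and the sublevel estimate. So does (b) when $|\mathbf t|\ge r_0$ throughout $T$.

Otherwise $s$ and $s'$ lie over one short arc. Each $\mathbf t$ is within $O(\varepsilon)$ of a chord from $I_{s'}$ to $I_s$, and the directions of these chords agree up to $O(l)$. Hence on $T_A$ the direction of $\mathbf t$ is within $O(1/A)$ of a fixed line. Now (D), with $\beta=A^{-1/2}$, proves (c).

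If $q$ and $q+t$ lie in $N_j$, the chord joining their projections is also within angle $O(1/A)$ of that line. In a graph chart, this says
$$\Big|\int_0^1f'(x+\sigma t^0)\,d\sigma-m\Big|\lesssim1/A,$$
where $m$ and $t^0=O(r_0)$ depend only on $T$ and the chart. By (H1), the first or second $x$-derivative of the integral is bounded away from zero. The sublevel estimate gives (b). ∎

*Proof of Proposition 2.* (a) There are no inflection points. In (H2), the first two derivatives settle every case except the sum with $q$ antipodal to $p$. That case is the definition of strong asymmetry. A caustic collision would have $p_3=p_4$, making $p_3$ the midpoint of $p_1$ and $p_2$. This contradicts strict convexity.

(b) Zero is generically a regular value. At distinct points of $F$, the positions, tangent directions and higher derivatives of $f_p$ are independent multijet coordinates. By the multijet transversality theorem [11, Theorem II.4.13], a generic $F$ therefore contains no $N$ distinct points satisfying more than $N$ prescribed independent conditions on these data.

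A failure of (H1), or of (H2) with $r=4$, imposes two conditions on one point or three conditions on two points.

For a caustic collision, the set $P=\{p_2,p_3,p_4\}$ has two or three elements. Parallelism and momentum conservation impose $|P|+1$ conditions on at most $|P|+1$ points. Hence generically $p_1\notin P$. The first two clauses of (H3) also hold generically, since each failure adds a condition.

Suppose another caustic collision has $p_1'\in P$. Its set $P'$ has a different tangent direction, so it is disjoint from $P$. The two conservation laws are independent, since the first involves at least two points of $P$ and the second exactly one. This gives $|P|+|P'|+2$ conditions on at most $|P|+|P'|+1$ points. ∎

## 3. Norms and propagators

### Local norms

For a function $f$ of one or several momenta, defined on a set $D$, put
$$\|f\|_{j,D}=\inf\Big\{\int\rho_j\,d|\mu|:\hat\mu=f\text{ on }D\Big\},\qquad \rho_j(x)=(1+\varepsilon_j|x_0|)^{1+\delta}(1+\varepsilon_j|\mathbf x|)^\delta .$$
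For several variables, $|x_0|$ and $|\mathbf x|$ denote maxima. For a translation invariant kernel, we use diameters and restrict to momentum conserving points. With at most four legs, this is equivalent to using a set of independent momenta. We omit $D$ for global norms.

These are Banach algebra norms. They decrease when $D$ shrinks or $j$ increases.

Suppose that $f$ is supported in a box with sides $O(\varepsilon),O(\varepsilon),O(l)$, and has three bounded derivatives in these units. Then $\|f\|_j\lesssim1$, by Plancherel and Cauchy–Schwarz, since $3>3/2+1+2\delta$. Smooth bumps of radius $A\varepsilon$, with $A\ge1$, also have bounded norm. For functions supported in a small disc, such bounds pass from $\mathbb R^2$ to $\mathbb T^2$: multiply by a fixed cutoff and sample the Fourier transform.

In particular, there are functions $\chi_s\ge0$ supported in $s$, with $\|\chi_s\|_j\lesssim1$ and $\sum_s\chi_s=1$ on $\{|E|\le2\varepsilon\}$.

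We also need a *freezing estimate*. For $i\le j$, on $|\kappa|\le A\varepsilon_j$,
$$\|f(p+\kappa,\cdot)-f(p,\cdot)\|_{j}\lesssim(A\varepsilon_j/\varepsilon_i)^\delta\|f\|_i .\tag{2}$$
Indeed, on this ball $e^{i\kappa x}-1$ has norm $O(\min(1,A\varepsilon_j|x|)\rho_j(x))$. Separating $\varepsilon_j|x|\le1$ from $\varepsilon_j|x|>1$ bounds this by $C(A\varepsilon_j/\varepsilon_i)^\delta\rho_i(x)$.

### Dressed propagators

Put $g_j=\exp(-j^{1/3})$. Let $\mathcal Q$ be the Banach space of sequences $(Q_j)_{j\ge0}$ of scalar functions, with $Q_j$ supported in $\{|E|\le5\varepsilon_{j+1}\}$ and
$$\|Q\|=\sup_j\,(\varepsilon_jg_j)^{-1}\max_s\|Q_j\|_{j,s}<\infty .$$
For $j=0$ we use the global norm. From now on $\|Q\|<\lambda$, where $\lambda$ is chosen small after $M$. Define
$$K(\mathbf k)=-\sum_iQ_i(0,\mathbf k),\qquad S=K+\sum_iQ_i,\qquad z(\mathbf k)=1-i\partial_0S(0,\mathbf k),$$
$$C_0=\frac{U-\nu_1}{E+S},\qquad D_j=\frac{\nu_j}{E+S},\qquad C_j=D_j-D_{j+1}\quad(j\ge1).$$
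Note that $Q_iC_j=0$ for $i>j$. Summing over sectors gives $\|K\|_0\lesssim\lambda\sum_i\varepsilon_i^{1/2-\delta}\lesssim\lambda$.

The function $\partial_0Q_i$ is $O(\lambda g_i)$, with $\delta$-Hölder constant $O(\lambda g_i\varepsilon_i^{-\delta})$. Therefore $z$ is continuous, $|S|\lesssim\lambda|k_0|$, and
$$|\partial_0S(k)-\partial_0S(k')|\ \text{ is negligible for }|k-k'|\lesssim\varepsilon_j .\tag{3}$$

For $p\in F$, define the linearized propagators
$$\bar G(k_0,\xi)=\frac1{iz(p)k_0-\xi},\qquad \bar D_j=\varphi\Big(\frac{k_0^2+\xi^2}{\varepsilon_j^2}\Big)\bar G,\qquad\bar C_j=\bar D_j-\bar D_{j+1}.$$

**Lemma 5.** (a) We have $\|\chi_sC_j\|_j\lesssim\varepsilon_j^{-1}$. The $L^1(dk)$ norms of $\chi_sC_j$, $\chi_sD_j$ and $\chi_sD_{j+1}$ are at most $\gamma_j^2:=C\varepsilon_jl_j$.

(b) Fix $n$ and put $A=j^n$. On $|k-(0,p)|\lesssim A\varepsilon_j$, the local norm of
$$\varepsilon_j\big[C_j(k)-\bar C_j(k_0,\nabla e(p)\cdot(\mathbf k-p))\big]$$
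is negligible, uniformly in $p$.

*Proof.* The $L^1$ bounds follow from $|E+S|\ge|E|/2$.

On the support of $C_j$, we may replace $S$ by $S_j=K+\sum_{i\le j}Q_i$. On $|k_0|\lesssim\varepsilon_j$, the function $e^{ik_0x_0}-1$ has norm at most $C(\varepsilon_j/\varepsilon_i)(1+\varepsilon_i|x_0|)^{1+\delta}$ for $i\le j$. So $Q_i(k)-Q_i(0,\mathbf k)$ has norm $O(\lambda g_i\varepsilon_j)$ on a sector of scale $j$.

For $i>j$, the function $Q_i(0,\mathbf k)$ consists of $O(l_j/l_i)$ sector pieces there. Its norm is $O(\lambda g_i\varepsilon_i(\varepsilon_j/\varepsilon_i)^{1/2+\delta})$. Summing gives $\|S_j\|_{j,s}\lesssim\lambda\varepsilon_j$. Now
$$C_j=\Theta\,(1+\tilde\Theta S_j)^{-1},\qquad\Theta=\frac{\nu_j-\nu_{j+1}}E,\qquad\tilde\Theta=\frac{\nu_{\sqrt2\varepsilon_j}-\nu_{\varepsilon_{j+1}/4}}E .\tag{4}$$
Both $\Theta$ and $\tilde\Theta$ have local norm $O(1/\varepsilon_j)$. A Neumann series proves (a).

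On the ball in (b), and for $i\le j$, the function
$$(e^{ik_0x_0}-1)e^{i(\mathbf k-p)\cdot\mathbf x}-ik_0x_0$$
has norm $O(A^C(\varepsilon_j/\varepsilon_i)^{1+\delta}\rho_i(x))$. To see this, use Taylor's formula when $\varepsilon_j|x|\le1$, and bound the two terms separately otherwise.

Apply this bound to $Q_i$ for $i\le j/2$, and the preceding bounds for $i>j/2$. It follows that $\varepsilon_j^{-1}(S_j-k_0\partial_0S(0,p))$ has negligible norm on the ball. Linearizing $e$ changes $\varepsilon_j\Theta$ and $\varepsilon_j\tilde\Theta$ by $O(A^C\varepsilon_j)$. Formula (4) gives (b). ∎

### Sector norms

For a nonnegative tensor $a(s_1,\dots,s_m)$, writing $\omega$ in a slot means summing that slot against $\omega$. Put $\theta=l\Omega$. Let $\|a\|$ be the least constant such that, for all choices of slots,
$$a(s_1,\dots,s_p,\omega,\dots,\omega)\le\|a\|\,\theta^{(p-1)/2}\prod_{b\le p}\omega(s_b)\qquad(p=1,3,5),\tag{$N_p$}$$
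$$\sum_{s_3}a(s_1,s_2,s_3,\omega,\dots,\omega)f(s_3)\le\|a\|\,\omega(s_1)\omega(s_2)\Big(l\sum_s f(s)^2\Big)^{1/2}.\tag{$N_*$}$$

**Lemma 6.** Summing one slot, or two slots along their diagonal, does not increase this norm. The contraction of $a$ and $b$ along one slot has norm at most $\|a\|\|b\|$.

*Proof.* The first claim follows from $\omega\ge1$. For $(N_p)$, one factor has an even number of fixed slots. Treat the shared slot as fixed in that factor and as summed in the other.

For $(N_*)$, let $f$ act on $a$. If $b$ has no fixed slot, use $(N_1)$ for $b$ and then $(N_*)$ for $a$. If it has one, use them in the opposite order. If it has two, note that the matrix $a(s,s',\omega,\dots,\omega)$ has $\ell^2$ operator norm at most $\|a\|$, by $(N_1)$ and Schur's test. Then use $(N_*)$ for $b$. ∎

Let $w$ be a Grassmann function with antisymmetric, translation invariant, particle number conserving kernels $w^{(m)}$ on $N_j$. Summing over spins and charges, define
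$$a_m(s_1,\dots,s_m)=\varepsilon^{-1}\gamma^{m-2}\|w^{(m)}\|_{j,s_1\times\dots\times s_m},\qquad\|w\|_{j,h}=\sum_mh^m\|a_m\| .$$

For a quartic kernel, let $|v|_j$ be its largest local norm on a product of four sectors. Three sectors determine a compatible fourth up to $O(1)$ choices, and $l\sum\omega^2\lesssim1$. Together with Lemma 3, this gives
$$\|v\|_{j,10}\lesssim|v|_j\lesssim\Omega^4\|v\|_{j,1}.\tag{5}$$

Sources will be described by *rooted* kernels $f^{(m)}$, $m\ge0$. These are finite measures without translation invariance, or kernels with an extra root leg held at the origin. For them we omit $\rho_j$ and put
$$a_m^\bullet=\gamma^m\|f^{(m)}\|_{s_1\times\dots\times s_m},\qquad\|f\|^\bullet_{j,h}=\sum_mh^ma_m^\bullet(\omega,\dots,\omega).$$

Finally, let $\|a_6\|_\beta$ be the $(N_1)$ constant restricted to tuples whose five summed sectors have tangent directions within $\beta$ of each other.

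**Lemma 7 (change of scale).** Restrict kernels from scale $i$ to scale $j>i$, and let $R=l_i/l_j$. The constant $C$ below is independent of $M$.

(a) The $(N_p)$ constant of an $m$-leg kernel is multiplied by at most
$$(CR^{1/100})^m\,R^{5-3m/2+(p-1)/2+(m-p-1)_+}.$$
The same holds for $(N_*)$ with $p=3$, and for kernels with any prescribed total momentum. The last exponent equals $(7-m-p)/2$ if $p<m$. It is at most $(6-m)/2$ whenever $m\ge3$.

(b) For rooted kernels the factor is $(CR^{1/100})^mR^{-m/2}$. There is a further factor $R^{-1}$ if $m\ge1$ and the total momentum is prescribed.

(c) For $m=6$, the new $(N_1)$ constant is $O(R^{-1/3}\|a_6\|+\|a_6\|_\beta)$, where $\beta=R^{-1/2}+Cl_i$.

*Proof.* Assign to each fine sector $s'$ a parent $s$ containing it. A parent has $O(R)$ children, and
$$1\lesssim\frac{\omega_j(s')}{\omega_i(s)}\lesssim R^{1/100},\qquad\sum_{s'\text{ child of }s}\Big(\frac{\omega_j(s')}{\omega_i(s)}\Big)^5\lesssim R .\tag{6}$$
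Local norms do not increase. Each summed slot has $O(R)$ choices, except that momentum conservation leaves only $O(m)$ for the last. The factors $\varepsilon^{-1}\gamma^{m-2}$ and $\gamma^m$ change by $R^{5-3m/2}$ and $R^{-3m/2}$ respectively. Also $\theta_i/\theta_j\le R$, and the $\ell^2$ slot in $(N_*)$ costs $O(R)$. This proves (a) and (b).

For (c), the normalization changes by $R^{-4}$. By (6) and the arithmetic–geometric mean inequality, each parent tuple has weighted count $O(R^4)$. This gives the term $\|a_6\|_\beta$.

In any other tuple, two summed sectors make an angle at least $\beta$. On their two arcs, the map $(p,q)\mapsto p\pm q$ has an inverse with Lipschitz constant $O(1/\beta)$. Once the other three summed sectors are chosen, this pair has $O(1/\beta)$ choices. The resulting factor is $O(R^{-4}R^{3}R^{1/20}/\beta)=O(R^{-1/3})$. ∎

## 4. One renormalization step

Let $e^{\Delta_C}$ denote Grassmann convolution with covariance $C$. Define
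$$\mathcal N_j(w)=e^{\Delta_{D_{j+1}}}\log\big(e^{\Delta_{C_j}}\exp(e^{-\Delta_{D_j}}w)\big)-w,$$
dropping constants that do not involve sources.

Self-contractions cancel, since $D_j=C_j+D_{j+1}$. So $\mathcal N_j(w)$ is the sum of all graphs with at least two vertices and no self-contractions, with *hard* lines $C_j$ and *soft* lines $D_{j+1}$, that are connected by their hard lines.

All identities between effective interactions are first understood as identities of formal sums of graphs. The convergent expansions below have these formal sums as their Taylor series.

We use two standard results.

**Tree formula** [9]. The $n$th truncated expectation is a sum over trees on $n$ labelled copies of the interaction. Each tree edge contracts two legs with $C$. The remaining legs are convolved with the covariance $\sigma_{ab}C$ between copies $a$ and $b$. The result is averaged over a probability measure on positive semidefinite matrices $\sigma$ with unit diagonal.

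**Determinant bound** [10, Theorem 1.3]. Let $C$ be a finite sum of Gram kernels with constants $\gamma_a$, each possibly multiplied by a time-ordering step function. If the $\sigma_{ij}$ are inner products of unit vectors, then every $n\times n$ determinant $\det(\sigma_{ij}C(x_i,y_j))$ has modulus at most $(\sum_a\gamma_a)^{2n}$.

A covariance with $L^1(dk)$ norm at most $\gamma^2$ is a Gram kernel with constant $\gamma$.

**Lemma 8.** For $\|w\|_{j,5}$ small, $\mathcal N_j(w)$ is analytic in $(w,Q)$, and
$$\|\mathcal N_j(w)\|_{j,1}\lesssim\|w\|_{j,5}^2.$$
For small rooted $f$,
$$\|\mathcal N_j(w+f)-\mathcal N_j(w)\|_{j,1}^\bullet\lesssim(\|w\|_{j,5}+\|f\|^\bullet_{j,5})\|f\|_{j,5}^\bullet .$$

*Proof.* For each tuple of sectors, choose a measure nearly attaining the local norm, and antisymmetrize. Use these measures as kernels for independent fields $\psi_s$ with covariances $\chi_sC_j$, $\chi_sD_j$ and $\chi_sD_{j+1}$. Every graph of this model agrees with the original graph on the product of its external sectors. It therefore suffices to estimate the new model.

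In a convolution, each leg is either kept or placed in a determinant, where it costs $\gamma$. By Lemma 6, a convolution is bounded from the norm with parameter $h+1$ to that with parameter $h$.

In the tree formula, integrate the tree lines using Lemma 5(a). The weight $\rho_j$ is submultiplicative along a tree. With our normalization, each tree line costs a constant and contracts two tensors along one slot. By Lemma 6, a vertex of tree degree $d$ costs at most
$$\partial_h^d\|w\|_{j,h+1}\le d!\,\|w\|_{j,h+2}.$$
Cayley's formula gives $\sum_{\rm trees}\prod_ad_a!\le C^nn!$. Hence the $n$th term of the logarithm is at most $(C\|w\|_{j,h+2})^n$. Including the two outer convolutions takes $h$ from 1 to 5. The linear term is exactly $w$, and uniform convergence gives analyticity.

If there is one rooted vertex, sum the sectors toward it using $(N_1)$. If there are several, cut tree lines until each component has one root, and bound the cut lines by their supremum $\gamma^2$. ∎

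### Bubbles

Normalize quartic kernels as fourth derivatives of the interaction. Write
$$k_1=k+t,\qquad k_3=k,\qquad k_2=k',\qquad k_4=k'+t,$$
and regard a quartic kernel as a matrix $Z(k,k';t)$ in pairs of spins. Let $Z^\flat$ be $Z$ with legs 3 and 4 exchanged. Define
$$Z\circ Z'=\int dq\,Z(k,q;t)\big[D_j(q)C_j(q+t)+C_j(q)D_{j+1}(q+t)\big]Z'(q,k';t).$$
The fixed loop sign and powers of $2\pi$ are absorbed in $dq$.

A *ladder* is a chain of quartic vertices joined by double lines. Particle–hole chains with labelled external legs have no symmetries, so their sum is $L_j(v)-L_j(v)^\flat$, where
$$L_j(v)=v\circ v+v\circ v\circ v+\cdots .$$

In each term of the bubble, use the momentum of the $D$ line as integration variable. For fixed external sectors and a fixed value of this variable, the $C_j$ line meets $O(1)$ sectors. So it has local norm $O(1/\varepsilon)$ in $t$. Each loop sector therefore contributes $O(l)|Z|_j|Z'|_j$, and
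$$|Z\circ Z'|_j\lesssim|Z|_j|Z'|_j .\tag{7}$$
By Lemma 4(b), restricting to $t\in T_A$ gains a factor $A^{-c}$. By the same argument and Lemma 4(a), a particle–particle bubble always gains $l^c$.

### Gains

**Lemma 9.** Suppose that $w$ has only kernels with $m\ge4$ and $\|w\|_{j,10}\le\lambda$, and that its quartic part satisfies $|v|_j\le\lambda$. Let $W=\mathcal N_j(w+Q_j)$. Then:

(a) $\|W^{(2)}\|_{j,1}\lesssim\lambda^2g_j$.

(b) $|W^{(4)}-L_j(v)+L_j(v)^\flat|_j\lesssim\lambda^2j^{-2}$.

(c) For $l\le\beta\le1/2$, the tensor of $W^{(6)}$ satisfies $\|a_6\|_\beta\lesssim\lambda^2(g_j+|\log\beta|^{-2})$.

*Proof.* By Lemma 8 and Cauchy's estimate, deleting $Q_j$ changes $W$ by $O(\lambda^2g_j)$. Since $\Omega^4g_j$ is negligible, (5) shows that we may delete it in all three claims.

Replace $w^{(m)}$ by $\zeta^mw^{(m)}$, with $|\zeta|\le2$. Cauchy's estimate shows that the graphs whose vertices have $N$ legs in total have a sum of norm $O(\lambda^22^{-N})$. There are at most $e^{CN^2}$ such graphs.

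Consider a seminorm bounded by $L\|\cdot\|_{j,1}$, and suppose that it is at most $C^N\lambda^2\tau$ on each graph. On the full sum it is then at most
$$C\lambda^2\big(e^{CN_0^2}\tau+L2^{-N_0}\big)\qquad\text{for every }N_0\ge1.\tag{8}$$

To estimate one graph, integrate a spanning tree of hard lines and bound the other lines by their suprema. Its tensor is at most $C^N$ times the contraction of the vertex tensors along all lines. Lemma 6 bounds every connected subgraph. We are free to choose the order of the sector sums.

(a) Choose a vertex that does not carry the fixed external leg and whose removal leaves the graph connected. This is possible because a spanning tree has two leaves. The vertex has at least three internal lines. Applying $(N_3)$ to it, and $(N_1)$ to the rest, gives $\tau=\theta$. Take $N_0=j^{2/5}$ in (8).

(b) First suppose that no vertex sends three lines into one component of its complement. Then every block of the graph is a single line or a cycle. With $n$ vertices there are at most $2(n-1)$ lines, with equality only if all blocks are double lines. Degree counting gives at least $2(n-1)$ lines. So all vertices are quartic and the graph is a ladder.

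Every other graph splits into two connected parts joined by at least three lines. Fix all four external sectors. If one part has at least three external legs, apply $(N_3)$ to both parts. If each has two, parity forces at least four connecting lines. Then apply $(N_1)$ to one part and $(N_5)$ to the other. Either way we gain $\theta^2$.

For the seminorm $|\cdot|_j$, this gives $\tau=l\Omega^6$, with $L=C\Omega^4$. Take $N_0=j^{2/5}$ again. By (7), ladders with $N>N_0$ contribute $O(\lambda^22^{-N_0})$. Particle–particle ladders contribute $O(\lambda^2l^c)$. This proves (b).

(c) Choose a vertex as in (a). If it has at least three internal lines, we gain $\theta$. If it has one internal line and five external legs, the rest is a two-leg graph, and we again gain $\theta$.

In the remaining cases, some summed external leg belongs to the rest of the graph. Given the sector of that leg, (D) confines the external legs of our vertex to $O(1)$ arcs of length $O(\beta^{1/2})$. If the vertex has two internal lines, $(N_*)$ gains $\beta^{1/8}$. If it has one, it is quartic, and Lemma 3 gains $\varpi(\beta^{1/2})^{-1/2}$.

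Thus in every case $\tau\lesssim\exp(-c|\log\beta|^{1/4})$. Take $N_0=|\log\beta|^{1/9}$ in (8). ∎

## 5. Absorbing the particle–hole ladders

Fix $p\in F$, and let $\bar D=\varphi(k_0^2+\xi^2)\bar G$. With the same normalization of the loop measure, define for $\tau\in\mathbb R^2$
$$P(\tau)=\int dk_0\int d\xi\,\big[\bar G(k)\bar G(k+\tau)-\bar D(k)\bar D(k+\tau)\big],\qquad k=(k_0,\xi).$$
The order of integration is part of the definition.

For bounded $\tau_0$, every derivative of $P$ is $O((1+|\tau_1|)^{-3/4})$. To see this, put $J=\bar G-\bar D$. This function is smooth, and it and its derivatives are $O((1+|k|)^{-1})$. The integrand is $\bar DJ+J\bar D+JJ$.

The first two terms are convolutions of $J$ with compactly supported integrable functions. In the third, the $\xi$-integral vanishes for $|k_0|>|\tau_0|+2$, because both poles lie on the same side of the real axis. The remaining $k_0$-range is bounded, and
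$$\int(1+|\xi|)^{-1}(1+|\xi+\tau_1|)^{-1}d\xi\lesssim(1+|\tau_1|)^{-3/4}.$$

By Plancherel, $P$ has bounded local norm on each strip $|\tau_0|\le C$. On the part $|\tau_1|\ge R$ of the strip, its norm is $O(R^{-1/4})$.

Let $\chi$ be a smooth cutoff to $|\mathbf t|\le r_0$, equal to 1 near zero. Set
$$P_j(p;t)=\frac{\chi(\mathbf t)}{|\nabla e(p)|}\,P\Big(\frac{t_0}{\varepsilon_j},\frac{\nabla e(p)\cdot\mathbf t}{\varepsilon_j}\Big),\qquad\dot P_j=P_{j+1}-P_j .$$
By scaling, $\dot P_j$ is $\chi/|\nabla e(p)|$ times the linearized bubble $\int(\bar D_j\bar D_j-\bar D_{j+1}\bar D_{j+1})$.

For a function $\Pi(p;t)$, write $\|\Pi\|_T=\int_F\|\Pi(p;\cdot)\|_{j,T}\,dp$. The preceding bounds and Lemma 4(c) give, for $\Pi=P_j$ and $\Pi=P_{j+1}$,
$$\|\Pi\|_T\lesssim1,\qquad\|\Pi\|_{T_A}\lesssim A^{-c}.\tag{9}$$

For kernels defined on $N_j\times N_j\times T$, put
$$|Z|_T=\max_{s,s'}\|Z\|_{j,s\times s'\times T},\qquad Z\Pi Z'=\int_FZ(k,p;t)\Pi(p;t)Z'(p,k';t)\,dp,$$
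where $p$ stands for the momentum $(0,p)$. This product has norm $O(|Z|_T\|\Pi\|_T|Z'|_T)$. The proof of (7) also works for $|\cdot|_T$, and $|Z|_j\lesssim\max_T|Z|_T$.

For a quartic kernel $u$, let $u^0(k,k')=u(k,k';0)$, and define
$$X_j(u)=\sum_{n\ge1}u^0(P_ju^0)^n .$$
This map is analytic near zero and is $O(|u|_j^2)$. Hence every small $v_j$ has a unique representation
$$v_j=u_j+X_j(u_j)-X_j(u_j)^\flat\tag{10}$$
with $u_j$ small, and $u_j$ depends on $v_j$ with a uniform Lipschitz constant. Put $d_1=u_1$, and $d_{j+1}=u_{j+1}-u_j$ on $N_{j+1}$.

**Lemma 10.** Suppose that $\sum_{i\le j}|d_i|_i\le\lambda$ and that $v_{j+1}=v_j+W^{(4)}$, with $W$ as in Lemma 9 for $v=v_j$. Then
$$|d_{j+1}|_{j+1}\lesssim\lambda^2j^{-2}+\lambda\sigma_j,\qquad\sigma_j=\sum_{i\le j}M^{-c(j-i)}|d_i|_i .$$

*Proof.* Write $u=u_j$ and $Y=u^0+X_j(u)$. The resolvent identity gives
$$X_{j+1}(u)-X_j(u)=\sum_{n\ge1}Y(\dot P_jY)^n .\tag{11}$$
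By (10) and Lemma 9(b), it suffices to compare $L_j(v_j)$ with (11). Note that
$$v_j=Y+(u-u^0)-X_j(u)^\flat .$$

*Step 1: the crossed rung.* The transfer momentum inside $X_j(u)^\flat(q,k';t)$ is $q-k'$. For a fixed sector of $k'$, all but $O(1)$ sectors of $q$ lie at distance at least $l$. For these, (9) with $A=1/l$ bounds the rung by $O(\lambda^2l^c)$. The other sectors have total weight $O(l)$ in the bubble. Thus
$$|Z\circ X_j(u)^\flat|_j\lesssim\lambda^2l^c|Z|_j ,$$
and the same holds in the opposite order.

*Step 2: freezing the transfer.* We have $u-u^0=\sum_{i\le j}(d_i-d_i^0)$. For $i<j$, put $A=(\varepsilon_i/\varepsilon_j)^{1/4}$. Split $T$ by a smooth cutoff into $T_A$ and $\{|\mathbf t|\le2A\varepsilon_j\}$.

On the first set, the adjacent bubble gains $A^{-c}$. On the second, apply (2) to an extension of $d_i$ from sectors of scale $i$. This gains $(A\varepsilon_j/\varepsilon_i)^\delta$. For $i=j$, use (7). Hence
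$$|Z\circ(u-u^0)|_j+|(u-u^0)\circ Z|_j\lesssim\sigma_j|Z|_j .$$
Replacing the rungs one at a time, Steps 1 and 2 give
$$|L_j(v_j)-L_j(Y)|_j\lesssim\lambda^2l^c+\lambda\sigma_j .$$

*Step 3: freezing the loop momentum.* Now replace the bubbles in $L_j(Y)$ by $\dot P_j$, one at a time. Since $Y=(1+YP_j)u^0=u^0(1+P_jY)$, the total error is at most
$$C\max_T|u^0\circ u^0-u^0\dot P_ju^0|_T .$$

Use the momentum $q$ of the $D$ line as integration variable. Introduce the coordinates $q_0$, $p=\pi(\mathbf q)$ and $\xi=\nabla e(p)\cdot(\mathbf q-p)$. Their Jacobian is $\mathcal J=|\nabla e(p)|^{-1}+O(\varepsilon_j)$. Put
$$\Pi(p;t)=\int dq_0\,d\xi\,\mathcal J\,\big[D_j(q)C_j(q+t)+D_{j+1}(q)C_j(q-t)\big].$$
The proof of (7) and Lemma 4(b) show that $\Pi$ satisfies (9).

The expressions $d_i^0\circ d_{i'}^0$ and $d_i^0\Pi d_{i'}^0$ differ only in that the inner argument, $q$ or $q-t$, is replaced by $(0,p)$. Repeat the splitting of Step 2, using the larger of $i$ and $i'$. On $T_A$ both expressions are small. On the other set the inner argument moves by $O(A\varepsilon_j)$, so (2) applies. Summing over $i,i'$ gives
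$$|u^0\circ u^0-u^0\Pi u^0|_T\lesssim\lambda\sigma_j .$$

*Step 4: linearizing.* Take $A=j^n$, with $n$ so large that $A^{-c}\le j^{-2}$. Bounded values of $j$ need no further estimate, so we may assume $A\le1/l$. On $T_A$, both $\Pi$ and $\dot P_j$ have norm $O(j^{-2})$.

On $|\mathbf t|\le2A\varepsilon_j$, Lemma 5(b) replaces $C_j$ by $\bar C_j$ with negligible error. By (3), replacing the $D$ lines by $\bar D$ lines changes them by a negligible multiple of $|(q_0,\xi)|^{-1}$, on a disc of radius $O(\varepsilon_j)$. Replacing $\mathcal J$ by $|\nabla e(p)|^{-1}$ costs $O(\varepsilon_j)$. The result is $\dot P_j$. Therefore $\|\Pi-\dot P_j\|_T\lesssim j^{-2}$, which completes the proof. ∎

## 6. The flow and the counterterm

Let $\|V\|<\lambda^2$ and $\|Q\|<\lambda$. We identify a function $Q_j$ with a quadratic interaction, normalized so that adding it changes a covariance $C$ to $C/(1-Q_jC)$.

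**The first step.** The difference $C_0-U/(ik_0-1)$ is integrable in momentum space. The Fourier transform of $U/(ik_0-1)$ is, up to sign, a step function times the Gram kernel $e^{-|x_0|}\check U(\mathbf x)$. So the determinant bound applies to $C_0$.

Moreover, $(U-\nu_1)/E-U/(ik_0-1)$ lies in $H^3$. The Neumann series (4), with $\Theta=(U-\nu_1)/E$ and $\tilde\Theta=(U-\nu_{\varepsilon_1/2})/E$, therefore gives $\|C_0\|_0\lesssim1$. The proof of Lemma 8, without sectors, shows that
$$W_0=e^{\Delta_{D_1}}\log\big(e^{\Delta_{C_0}}e^{V+Q_0}\big)-Q_0$$
is analytic and has global norm $O(\lambda^2)$, for any fixed weight per leg.

**The later steps.** For $j\ge1$, define
$$w_j=\sum_{i<j}W_i^{(\ge4)}\Big|_{N_j},\qquad v_j=w_j^{(4)},\qquad W_j=\mathcal N_j(w_j+Q_j).$$
We claim that, for all $j$,
$$\|w_j\|_{j,10}\le\lambda,\qquad|v_j|_j\le\lambda,\qquad\sum_{i\le j}|d_i|_i\le\lambda .\tag{12}$$

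This holds for $j=1$. Assume it at all scales below $j$. Lemma 9(b) and (7) give $|v_j|_j\le2\lambda$, so $u_j$ is defined. Summing Lemma 10 gives $\sum_{i\le j}|d_i|_i\lesssim\lambda^2$. By (10) and (5), both $|v_j|_j$ and $\|v_j\|_{j,10}$ are $O(\lambda^2)$.

For the higher kernels, use $\|W_i\|_{i,1}\lesssim\lambda^2$ and Lemma 7. If $m\ge8$, or if $m=6$ and the condition is not $(N_1)$, the factor in Lemma 7(a) is at most $(CR^{-1/10})^m$. For large $M$, this absorbs $10^m$ and is summable in $j-i$.

In the remaining case, Lemmas 7(c) and 9(c) give the bound
$$C\lambda^2+C\lambda^2\sum_{1\le i<j}\big(M^{-(j-i)/6}+g_i+\min(i,j-i)^{-2}\big)\lesssim\lambda^2 .$$
The first term accounts for $W_0$. All three quantities in (12) are thus $O(\lambda^2)$, uniformly in $j$. For small $\lambda$, this closes the induction.

**The fixed point.** By $SU(2)$ invariance, $W_j^{(2)}$ is scalar in spin. Define
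$$Q_j'=-\nu_{3\varepsilon_{j+1}}W_j^{(2)}\qquad(j\ge0).$$
By Lemma 9(a), the map $(Q,V)\mapsto Q'$ is analytic with values in $\mathcal Q$, and $\|Q'\|\lesssim\lambda^2$. By Cauchy's estimate, it is a contraction of $\{\|Q\|\le\lambda/2\}$. Its fixed point $Q(V)$ is analytic in $V$, and $Q(0)=0$.

This defines $K(V)$ and $z$, and proves part 1 of Theorem 1. The Schwarz lemma gives $z=1+O(\|V\|)$.

Complex conjugation combined with frequency reversal commutes with the construction. If it fixes $V$, then by uniqueness it fixes $Q(V)$. In that case $K$ and $z$ are real.

## 7. Green's functions

Put
$$G^\Lambda=\frac{U-\nu_\Lambda}{E+(1-\nu_\Lambda)S}.$$
Then $G^\Lambda/(1-G^\Lambda\sum_iQ_i)=C^\Lambda$. So the model of Theorem 1 has the same perturbation series as the model with covariance $G^\Lambda$ and interaction $V+\sum_iQ_i$.

Choose $J$ with $\varepsilon_{J+1}<2\Lambda\le\varepsilon_J$. Then
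$$G^\Lambda=C_0+\dots+C_{J-1}+\frac{\nu_J-\nu_\Lambda}{E+(1-\nu_\Lambda)S}.$$
The last covariance satisfies Lemma 5(a) at scale $J$, by the same proof.

A term $Q_i$ does not take part in any step before step $i$, because the supports are disjoint. At the fixed point, $Q_j+W_j^{(2)}=0$ on $N_{j+1}$. Hence, up to a constant, the effective interaction before step $j\le J$ is
$$e^{-\Delta_{D_j}}w_j+\sum_{i\ge j}Q_i\qquad\text{on }N_j .$$
Only the last integration depends on $\Lambda$, and the proof of Lemma 8 bounds it.

### Proof of part 2

Add the source $\sum_{a=1}^{2n}\eta_a\psi^\#(x_a)$, where the $\eta_a$ are Grassmann parameters and each $\psi^\#$ is $\psi$ or $\bar\psi$. Multiply it by a small constant depending only on $n$, and sum norms over monomials in $\eta$.

Let $f_j$ be the part of the Wick-ordered effective interaction that depends on both $\eta$ and the fields. It is rooted. By Lemma 8, a step at most doubles its norm. By Lemma 7(b), the following change of scale divides the norm by at least 4 when $M$ is large. Thus $\|f_j\|_{j,10}^\bullet\lesssim2^{-j}$, uniformly in the points $x_a$.

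Step $j$ changes the field-independent term by $O(2^{-j})$, and the last integration changes it by $O(2^{-J})$. Up to normalization, the coefficient of $\eta_1\cdots\eta_{2n}$ in this term is $G^\Lambda_{2n}$. It is therefore bounded and analytic on $\mathcal B=\{\|V\|<\lambda^2\}$, and it converges uniformly as $\Lambda\to0$. ∎

### Proof of part 3

We have $\hat G_2^\Lambda=G^\Lambda+(G^\Lambda)^2\Gamma^\Lambda$, where $\Gamma^\Lambda$ is the two-leg kernel of the final effective interaction. Fix $k$ with $E(k)\ne0$. Let $j=j(k)$ be the largest index with $k\in N_j$, or 0 if there is none.

If $j\ge J$ and $G^\Lambda(k)\ne0$, the last integration gives $\Gamma^\Lambda(k)=O(\lambda\varepsilon_J)=O(\lambda|E|)$.

Now let $j<J$. The steps before $j$ contribute nothing at $k$. Step $j$ contributes $Q_j(k)+W_j^{(2)}(k)=O(\lambda\varepsilon_jg_j)$.

For the steps $i>j$, we follow kernels with two *marked* legs of momentum $k$, one incoming and one outgoing. Marked legs carry no sector index, and each occurs at most once in a term. We take the incoming leg as the root. Let $s$ be a sector of scale $j$ containing $k$, and multiply the outgoing marked leg by
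$$\alpha_i=\gamma_j\omega(s)M^{-7(i-j)/8}.$$
For $j=0$, read $\gamma_j\omega(s)=1$.

Let $f_i'$ consist of the field-dependent terms with only the outgoing marked leg. Let $f_i$ consist of the field-dependent rooted terms. We claim that
$$\|f_i'\|_{i,10}\lesssim\lambda,\qquad\|f_i\|_{i,10}^\bullet\lesssim\lambda\varepsilon_j\gamma_j\omega(s)M^{-9(i-j)/8}.\tag{13}$$

Just after step $j$, these bounds hold with $h=1$, by the definition of the norms and $(N_1)$. The choice of marked legs costs at most $m^2$, which the next change of scale absorbs. Each later step at most doubles the two norms.

For $i>j$, a kernel with one marked leg has $m\ge3$ ordinary legs. Indeed, $m$ is odd, and $m=1$ would force $k\in N_i$. A field-dependent kernel with both marked legs has $m\ge2$.

Apply Lemma 7 with $R=M^{1/2}$ large. The norm of $f'$ grows by at most $\frac12R^{7/4}$, which the change of $\alpha_i$ compensates. Apart from the factor $(CR^{1/100})^m$, rooted terms with one marked leg gain $R^{-1-m/2}\le R^{-5/2}$. Those with two gain $R^{-1-m/2}R^{-7/4}$. In both cases the total factor is at most $\frac12R^{-9/4}$. This proves (13).

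Consider the graphs at step $i$ whose only external legs are the two marked ones. Deleting $Q_i$ costs $O(g_i)\|f_i\|^\bullet_{i,10}$. Each remaining graph has a non-root vertex whose removal leaves it connected. That vertex has at least three internal lines, so it gains $\theta_i$.

The argument leading to (8) applies equally to the rooted norm. It bounds the contribution of step $i$ to $\Gamma^\Lambda(k)$ by
$$Cg_i\alpha_i^{-1}\|f_i\|^\bullet_{i,10}\lesssim\lambda\varepsilon_jg_iM^{-(i-j)/4}.$$
The last integration obeys the same bound with $i=J$, without the factor $g_J$.

Consequently $|\Gamma^\Lambda|\lesssim\lambda\min(|E|,1)$ on the support of $G^\Lambda$. Moreover, $\Gamma^\Lambda$ converges, uniformly away from $\{0\}\times F$, to a function $\Gamma$ with
$$|\Gamma(k)|\lesssim\lambda\varepsilon_{j(k)}g_{j(k)}.\tag{14}$$
Each Taylor coefficient of $\Gamma^\Lambda$ is continuous in $k$. By Cauchy's estimates and uniform convergence, $\Gamma$ is continuous off $\{0\}\times F$.

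By dominated convergence, $\hat G_2^\Lambda-U/E$ converges in $L^1$. Hence
$$\hat G_2=\frac U{E+S}+\frac{U^2\,\Gamma}{(E+S)^2}.\tag{15}$$
Part 3 follows from (3), (14) and (15). ∎

### Proof of part 4

Write
$$\hat G_2=\frac UE+U\,\mathbf 1_{|k_0|\le1}\Big(\frac1{izk_0-e}-\frac1E\Big)+\mathcal R .$$
For large $|k_0|$, we have $\mathcal R=O(k_0^{-2})$. For $\varepsilon_{j+1}\le|k_0|\le\varepsilon_j$, estimates (3) and (14) bound $|k_0\mathcal R|$ by a negligible sequence, uniformly in $\mathbf k$. Here we use $g_i/\varepsilon_i\lesssim g_j/\varepsilon_j$ for $i\le j+1$.

So $\mathcal R$ has an integrable majorant depending only on $k_0$, and it contributes a continuous function to $n$. For $e\ne0$, the other terms contribute
$$U\Big[\mathbf 1_{e<0}-\frac1{\pi z}\arctan\frac ze+\frac1\pi\arctan\frac1e\Big].$$
This expression is continuous off $F$. Its jump at $p\in F$ is $1+1/z(p)-1=1/z(p)$. This completes the proof of Theorem 1. ∎
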